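\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{counter}{counter}[section]
\newtheorem{definition}[counter]{Definition}
\newtheorem{theorem}[counter]{Theorem}
\newtheorem{proposition}[counter]{Proposition}
\newtheorem{lemma}[counter]{Lemma}
\newtheorem{example}[counter]{Example}
\newtheorem{corollary}[counter]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{maintheorem}{Main Theorem}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\into}{\hookrightarrow}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\hf}{\operatorname{hf}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\can}{\mathrm{can}}
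\newcommand{\hW}{\widehat W}

\title[Contact isotopy classes of links of simple singularities]{Infinitely many contact isotopy classes of links of simple singularities in the 5-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask how far the link of a surface singularity in $\C^3$ is determined, as a contact submanifold, by topological data.
For every simple singularity other than $A_1$ and $A_2$, we construct infinitely many contact embeddings of the link into the standard $5$-sphere which are formally isotopic to the inclusion map and whose complements are pairwise non-contactomorphic.
Infinite families in standard spheres were previously known from dimension $7$ on.
We also construct such families in every closed contact $5$-manifold with vanishing first Betti number.
The embeddings are bindings of open books, and we distinguish them by the growth of Lagrangian Floer homology under the monodromy.
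\end{abstract}

\section{Introduction}\label{section:intro}

The link $K$ of an isolated surface singularity in $\C^3$ carries a canonical contact structure $\xi_\can$, and its inclusion map
\[f \colon (K,\xi_\can) \into (S^5,\xi_\std)\]
is a contact embedding.
M.~Tanabe \cite{Tan24} used this fact to determine the regular homotopy class of $f$.
He showed that the Wu invariant of a contact embedding vanishes for a suitable parallelization, and that the remaining invariant of \cite{SST02} is given by the signature of the Milnor fiber and the homology of $K$.

Regular homotopy is the weakest of four equivalence relations between contact embeddings:
\[\text{contact isotopy} \ \Rightarrow\ \text{formal isotopy} \ \Rightarrow\ \text{isotopy} \ \Rightarrow\ \text{regular homotopy}.\]
A formal isotopy is a smooth isotopy together with the evident bundle data (Definition \ref{dfn:formal}). Thus the last three relations belong to differential topology. This paper concerns the gap between them and the first one.

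\begin{problem}\label{Q:sphere}
{\it Can the formal isotopy class of the inclusion map of a link, or of any contact embedding of a closed $3$-manifold into $(S^5,\xi_\std)$, contain infinitely many contact isotopy classes?}
\end{problem}

Let us recall what is known about contact embeddings of codimension two in dimensions at least $5$.
Their existence is a topological matter: after work of N.~Kasuya \cite{Kas16} and others, Casals--Pancholi--Presas \cite{CPP21} showed that every formal class contains a contact embedding.
Uniqueness fails.
R.~Casals and J.~Etnyre \cite{CE20} found, in each standard sphere, two formally isotopic embeddings which are not contact isotopic. In $S^5$ their submanifold is the link of $A_1$.
They conjectured that infinite families exist.
Further invariants and examples are due to C\^ot\'e--Fauteux-Chapleau \cite{CF24} and Avdek \cite{Avd23}.

Z.~Zhou \cite{Zho21} constructed infinite families in the standard spheres of dimension at least $7$, and left dimension $5$ open.
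His invariant comes from symplectic fillings of branched covers, and it needs a condition on the indices of Reeb orbits to be independent of the filling.
To our knowledge, no infinite family in $(S^5,\xi_\std)$ has been found since.
We answer Problem \ref{Q:sphere} affirmatively, and the examples are links of simple singularities.

\begin{maintheorem}\label{main:sphere}
{\em
Let $K$ be the link of a simple singularity other than $A_1$ and $A_2$.
Then there are infinitely many contact embeddings $(K,\xi_\can)\into(S^5,\xi_\std)$, one of which is the inclusion map $f$, with the following properties.
\begin{itemize}
\item[(a)] Each of them is formally isotopic to $f$.
\item[(b)] Each image is the binding of an open book which supports $\xi_\std$ and whose page is the Milnor fiber.
\item[(c)] The complements of the images are pairwise non-contactomorphic.
\end{itemize}
In particular, no two of them are contact isotopic, even after reparametrization.
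}
\end{maintheorem}

The proof has three steps.
First, we change the Milnor monodromy by applying the $2k$-th power of a Dehn twist to one vanishing cycle.
The resulting open book is still a positive stabilization, so it still describes the standard sphere.
Second, the square of a $4$-dimensional Dehn twist is smoothly trivial. Hence the new binding is isotopic to the old one, and obstruction theory on $\SO(5)/\U(2)$ makes the isotopy formal.
Third, we distinguish the complements.

The main tool for the third step is Theorem \ref{thm:comparison}. If two open books have contactomorphic binding complements, then the growth of Floer homology under one monodromy is bounded by the Lipschitz constant of the other.
This needs no grading, no condition on indices and no filling of the ambient manifold.
For our $k$-th monodromy, Floer homology grows at least like $k^{2m}$ under the $m$-th iterate (Proposition \ref{prop:growth}), so infinitely many different complements occur.

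\vspace{6pt}

Since the tool makes no use of the ambient manifold being a sphere, we can pose a second problem.

\begin{problem}\label{Q:general}
{\it Which contact $5$-manifolds contain infinitely many contact isotopy classes of contact $3$-submanifolds within one formal class?}
\end{problem}

\begin{maintheorem}\label{main:general}
{\em
Let $(Y,\xi)$ be any closed connected cooriented contact $5$-manifold with $H^1(Y;\Z)=0$.
Let $B$ be the binding of a supporting open book with Weinstein page (which always exists), and let $K$ be the link of $A_3$.
Then the contact connected sum $B\#K$ has infinitely many contact embeddings into $(Y,\xi)$ which are formally isotopic to each other and whose complements are pairwise non-contactomorphic.
}
\end{maintheorem}

The manifold $Y$ may be fillable, tight or overtwisted. If $Y$ is the standard sphere, then $B$ may be the link of any isolated surface singularity.

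Our method does not decide the question for the unknotted $S^3$ or for the links of $A_1$ and $A_2$. In particular, it does not produce infinitely many embeddings of the particular submanifold considered in \cite{CE20}.

Several ideas are borrowed.
The monodromies are $4$-dimensional analogues of the braids with which H.~Morton \cite{Mor78} obtained infinitely many fibered knots with one Alexander polynomial.
The closest precedent for Theorem \ref{thm:comparison} is M.~McLean's result \cite{McL19} that fixed point Floer homology of a graded monodromy is an invariant of the binding; we do not use it.
Growth of Floer homology was used to distinguish contact structures by Alves--Meiwes \cite{AM19}.
We take an averaging argument from \c{C}ineli--Ginzburg--G\"urel \cite{CGG24}, and \S\ref{section:growth} is a ping-pong argument in the spirit of Keating \cite{Kea14}.

\subsection*{Organization}

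In \S\ref{section:ob}, we recall open books and construct the embeddings.
In \S\ref{section:formal}, we show that they are formally isotopic.
\S\ref{section:floer} contains the comparison theorem, and \S\ref{section:growth} the growth estimate.
The main theorems are proved in \S\ref{section:main}.

Contact manifolds are cooriented. In statements that two contact manifolds are not contactomorphic, we allow maps reversing the coorientation.

\section{Simple singularities and their open books}\label{section:ob}

\subsection{Basic notions}

Let $(W,\lambda)$ be a $4$-dimensional Liouville domain with connected boundary $K$, and put $\lambda_K=\lambda|_K$.
Its completion is $\hW=W\cup([0,\infty)\times K)$, with $\lambda=e^s\lambda_K$ on the end.
By a {\it monodromy} we mean a diffeomorphism $\phi$ of $\hW$ such that $\phi^*\lambda-\lambda=dc$, where both $\phi$ and the function $c$ are supported in the interior of $W$.
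The right-handed Dehn twist $\tau_V$ along a Lagrangian sphere $V$ is an example.

\begin{definition}[open book]\label{dfn:ob}
Choose $T\ge 2\pi$ with $T>\max|c|$. The map
\[\sigma\colon \hW\times\R\to\hW\times\R,\qquad \sigma(x,z)=(\phi(x),\,z-c(x)-T)\]
preserves the contact form $\alpha=dz+\lambda$.
On the end of the quotient $(\hW\times\R)/\sigma$, put $r^2=Te^{-s}/2\pi$ and $\theta=2\pi z/T$.
The contact structure there is $\ker(\lambda_K+r^2d\theta)$, so it extends over $K=\{r=0\}$.
The resulting closed contact manifold is denoted by $\OB(W,\phi)$. We call $W$ its {\it page} and $K$ its {\it binding}.
\end{definition}

The neighborhood $K\times D^2=\{r\le1\}$ of the binding does not depend on $\phi$.
The complement of the binding has the infinite cyclic cover $\hW\times\R$, with deck transformation $\sigma$.
We call the corresponding element of $H^1(\OB(W,\phi)\setminus K;\Z)$ the {\it fibration class}. It is primitive.

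We use the following standard facts; see \cite{Gir02,vK17}.

\begin{itemize}
\item[(O1)] Up to a contactomorphism preserving the binding, $\OB(W,\phi)$ does not depend on $T$, and does not change when $\phi$ is conjugated by a monodromy.
\item[(O2)] Let $W$ be obtained from $W'$ by attaching a Weinstein handle along the Legendrian boundary of a Lagrangian disk. Let $S\subset W$ be the sphere formed by this disk and the core. Then $\OB(W,\tau_S\phi')\cong\OB(W',\phi')$ for every monodromy $\phi'$ of $W'$.
\item[(O3)] $\OB(W_0\natural W_1,\phi_0\phi_1)$ is the contact connected sum of $\OB(W_0,\phi_0)$ and $\OB(W_1,\phi_1)$, performed at points of the bindings. Its binding is the connected sum of the bindings.
\item[(O4)] Every closed connected contact $5$-manifold is of the form $\OB(W,\phi)$ with $W$ Weinstein.
\end{itemize}

\subsection{Simple singularities}\label{subsection:simple}

Let $G$ be a Dynkin diagram of type $A$, $D$ or $E$.
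The Milnor fiber of the corresponding singularity is the plumbing $X(G)$ of copies of $DT^*S^2$ along $G$. The zero sections $S_v$, indexed by the vertices, form a distinguished basis of vanishing cycles.
The Milnor fibration gives a contactomorphism
\begin{equation}\label{eq:milnor}
\OB\Bigl(X(G),\prod_v\tau_{S_v}\Bigr)\cong(S^5,\xi_\std)
\end{equation}
which takes the binding to the link; see \cite{Gir02,KS02} and \cite[\S 20]{Sei08}.
As $G$ is a tree, all orderings of the product are conjugate, and we may choose any of them.

\subsection{Twisted monodromies}

\begin{definition}[admissible configuration]\label{dfn:adm}
An {\it admissible configuration} in $W$ consists of Lagrangian spheres $S,L,M_1,\dots,M_d$ with $d\ge1$, and a monodromy $\phi''$, such that
\begin{itemize}
\item[(i)] the spheres $S,M_1,\dots,M_d$ are pairwise disjoint, and each of them meets $L$ transversely in one point;
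\item[(ii)] $\phi''$ is the identity near $S\cup L$.
\end{itemize}
We take $\tau_L$ to be supported where $\phi''$ is the identity. For $k\ge0$, we put
\[\phi'=\tau_L\tau_{M_1}\cdots\tau_{M_d}\phi'',\qquad V_k=\tau_L^{2k}(S),\qquad
\phi_k=\tau_{V_k}\phi'=\tau_L^{2k}\tau_S\tau_L^{-2k}\phi'.\]
\end{definition}

\begin{example}\label{eg:ADE}
Suppose that $G$ has at least three vertices, and let $W=X(G)$.
Let $S$ correspond to a leaf, $L$ to its neighbor, and $M_1,\dots,M_d$ to the other neighbors of $L$.
Let $\phi''$ be the product of the twists along the remaining zero sections.
This configuration is admissible, and $\phi_0$ is the monodromy in \eqref{eq:milnor}.
\end{example}

In the situation of Example \ref{eg:ADE}, put $Y_k=\OB(X(G),\phi_k)$.
Let $H_0\colon Y_0\to S^5$ be the contactomorphism \eqref{eq:milnor}, by which we identify the binding $K$ with the link.
Fix a closed Darboux ball $\Delta\subset K\times D^2$ which meets $K$ in a standard $3$-ball. It is a subset of every $Y_k$.

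\begin{proposition}\label{prop:standard}
{\em
For every $k$, there is a contactomorphism $H_k\colon Y_k\to(S^5,\xi_\std)$ which agrees with $H_0$ on $\Delta$.
}
\end{proposition}

\begin{proof}
Let $W'$ be the plumbing along $G$ with the chosen leaf removed.
Then $X(G)$ is obtained from $W'$ as in (O2), the disk being a cotangent fiber of $L$.
Both $\phi'$ and $\psi=\tau_L^{2k}$ are monodromies of $W'$. By (O1) and (O2),
\[Y_k\cong\OB(X(G),\tau_S\psi^{-1}\phi'\psi)\cong\OB(W',\psi^{-1}\phi'\psi)\cong\OB(W',\phi')\cong Y_0.\]
These contactomorphisms preserve coorientations.
By the contact disk theorem \cite[Theorem 2.6.7]{Gei08}, we can compose with a contact isotopy of $S^5$ to achieve agreement on $\Delta$.
\end{proof}

We thus obtain contact embeddings
\[f_k=H_k|_K\colon(K,\xi_\can)\into(S^5,\xi_\std),\qquad f_0=f.\]

\section{Formal isotopies of contact embeddings}\label{section:formal}

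\begin{definition}[formal isotopy, cf.~\cite{CE20}]\label{dfn:formal}
Let $(K,\xi_K)$ and $(Y,\xi)$ be contact manifolds.
A fiberwise injective bundle map $F\colon TK\to TY$ is {\it isocontact} if $F^{-1}(\xi)=\xi_K$ and $F$ respects the coorientations and the conformal symplectic structures.
A {\it formal contact embedding} is an embedding $g\colon K\into Y$ with a homotopy of fiberwise injective bundle maps over $g$, from $dg$ to an isocontact one.
A contact embedding is regarded as formal by means of the constant homotopy.
A {\it formal isotopy} is a path of formal contact embeddings.
\end{definition}

The next proof uses the same bundle over $\SO(5)/\U(2)$ as the computation of the Wu invariant in \cite{Tan24}.

\begin{lemma}\label{lem:formal}
{\em
Let $K$ be a closed connected contact $3$-manifold with $H^1(K;\Z)=0$.
Let $g_t\colon K\into Y^5$, $t\in I=[0,1]$, be a smooth isotopy between contact embeddings, stationary on a $3$-ball $\Delta_K\subset K$.
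Then $g_t$ extends to a formal isotopy from $g_0$ to $g_1$ which is stationary on $\Delta_K$.
}
\end{lemma}

\begin{proof}
Consider the bundle over $K\times I$ whose fiber at $(x,t)$ consists of the linear injections $T_xK\to T_{g_t(x)}Y$, and its subbundle of isocontact injections.
The section $dg_t$ lies in the subbundle over $(K\times\partial I)\cup(\Delta_K\times I)$.
We have to deform it into the subbundle relative to this set.

The pair of fibers is homotopy equivalent to $(\SO(5)/\SO(2),\,\U(2)/\U(1))$.
The subspace is the fiber of the bundle
\[\SO(5)/\SO(2)\to\SO(5)/\U(2)\cong\C P^3.\]
So the relative homotopy groups of the pair are those of $\C P^3$.
In degrees at most $4$, the only nonzero one is $\pi_2=\Z$.
The coefficients are untwisted, since the structure groups reduce to the connected groups $\U(1)$ and $\U(2)$.
The only obstruction therefore lies in
\[H^2\bigl((K,\Delta_K)\times(I,\partial I);\Z\bigr)\cong H^1(K,\Delta_K;\Z)=0.\qedhere\]
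\end{proof}

\begin{proposition}\label{prop:formal}
{\em
Each $f_k$ is formally isotopic to $f_0$. The formal isotopy can be chosen to be induced by a smooth ambient isotopy, and stationary on a fixed smaller ball in $\Delta$.
}
\end{proposition}

\begin{proof}
The map $\tau_L^2$ is smoothly isotopic to the identity with compact support \cite{Sei08b}.
Hence $\phi_k$ and $\phi_0$ are smoothly isotopic relative to the end of the page.
This gives a diffeomorphism $J\colon Y_0\to Y_k$ which is the identity on $K\times D^2$.
The diffeomorphism $H_kJH_0^{-1}$ of $S^5$ takes $f_0$ to $f_k$, and it is the identity on $H_0(\Delta)$.

The group $\pi_0\mathrm{Diff}(D^5,\partial D^5)$ is isomorphic to the group of homotopy $6$-spheres \cite{Cer70}, which vanishes \cite{KM63}.
So this diffeomorphism is isotopic to the identity relative to a smaller ball.
Since $K$ has finite fundamental group, Lemma \ref{lem:formal} applies.
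\end{proof}

\section{General properties of the growth of Floer homology}\label{section:floer}

\subsection{Floer homology}

For closed connected exact Lagrangians $L_0,L_1\subset\hW$, let $\hf(L_0,L_1)$ be the dimension of their ungraded Floer homology over $\Z/2$.
It is symmetric and invariant under Hamiltonian isotopies of either argument. It does not change when one monodromy is applied to both arguments, and it may be computed in any Liouville subdomain containing them.
We need three further known facts.

\begin{itemize}
\item[(F1)] For pairwise disjoint Lagrangian spheres $M_1,\dots,M_d$,
\[\Bigl|\hf(L_0,\tau_{M_1}\cdots\tau_{M_d}L_1)-\sum_i\hf(L_0,M_i)\hf(M_i,L_1)\Bigr|\le\hf(L_0,L_1).\]
\end{itemize}
For $d=1$, this follows from Seidel's exact sequence \cite{Sei03}.
More precisely, $\tau_M L_1$ is the cone of the evaluation map $CF(M,L_1)\otimes M\to L_1$; see \cite[\S 17]{Sei08}, and \cite{Kea14} for our coefficients.
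As $CF(M_i,M_j)=0$ for $i\ne j$, the iterated cone is the cone of the sum of the $d$ evaluation maps. This gives the general case.

\begin{itemize}
\item[(F2)] Let $S$ and $M$ be disjoint Lagrangian spheres, each meeting the Lagrangian sphere $L$ transversely in one point. Then $\hf(M,\tau_L^jS)=|j|$ and $\hf(S,\tau_LS)=1$.
\end{itemize}
This is the formula of Khovanov--Seidel \cite[Theorem 1.3]{KS02}, applied in the $A_3$ plumbing around $S\cup L\cup M$. It expresses $\hf$ as twice a geometric intersection number of arcs in the disk.

\begin{itemize}
\item[(F3)] Give $\hW\times\R^2$ the Liouville form $\lambda+y\,dz$.
Let $b\colon\R\to\R$ be a negative constant near $-\infty$ and a positive constant near $+\infty$.
Let $N_0$ and $N_1$ be images of $L_0\times\{z=b(y)\}$ and $L_1\times\{z=0\}$ under compactly supported Hamiltonian diffeomorphisms.
If they are transverse, then $\#(N_0\cap N_1)\ge\hf(L_0,L_1)$.
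\end{itemize}
Indeed, Floer homology is defined and Hamiltonian invariant for exact Lagrangians with such disjoint straight ends \cite{BC13}. After a compactly supported deformation, the two plane curves meet in one point, and the K\"unneth formula applies.

\subsection{Counting chords}

If $\lambda|_{L_i}=dq_i$, then $\Lambda_i=\{(x,-q_i(x)) \mid x\in L_i\}$ is a Legendrian lift of $L_i$ to $(\hW\times\R,\alpha)$.
Vertical segments from $\Lambda_0$ to $\Lambda_1$ correspond to points of $L_0\cap L_1$, so their number is bounded below by Floer homology.
We show that the same bound holds for any other Reeb flow which moves everything from the bottom to the top.

\begin{lemma}\label{lem:chords}
{\em
Let $\Phi^t$ be the flow of a complete contact vector field $X$ on $\hW\times\R$, transverse to $\ker\alpha$.
Assume that $z\circ\Phi^t\to\pm\infty$ as $t\to\pm\infty$, uniformly on compact sets.
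If the map
\[\R\times\Lambda_0\to\hW\times\R,\qquad(t,p)\mapsto\Phi^t(p)\]
is transverse to $\Lambda_1$, then the preimage of $\Lambda_1$ has at least $\hf(L_0,L_1)$ points.
}
\end{lemma}

\begin{proof}
{\it Step 1: cylinders.}
Let $Z^s$ be the Liouville flow of $\hW$.
The map $(x,z,y)\mapsto(Z^{\log y}(x),z,y)$ identifies the symplectization $(\hW\times\R\times\R_{>0},\,y\alpha)$ with the part $y>0$ of $(\hW\times\R^2,\lambda+y\,dz)$.
For functions $u\colon\R\to\R_{>0}$ and $b\colon\R\to\R$, put
\[N_i(u,b)=\bigl\{\bigl(Z^{\log u(y)}(x),\ b(y)-u'(y)q_i(x),\ y\bigr)\bigm| x\in L_i,\ y\in\R\bigr\}.\]
The Liouville form restricts to it as $d\bigl((u-yu')q_i\bigr)+yb'\,dy$, so it is an exact Lagrangian.
Where $u(y)=y$ and $b=0$, it is the cylinder over $\Lambda_i$.

Suppose that $u=1$ outside a compact set.
Interpolating linearly between $1$ and $u$ gives an exact Lagrangian isotopy whose primitives do not change outside a compact set.
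So $N_i(u,b)$ is the image of $L_i\times\{z=b(y)\}$ under a compactly supported Hamiltonian diffeomorphism.

\smallskip
{\it Step 2: bending one cylinder along the flow.}
Choose $R>\max|q_1|$.
Choose $A>0$ such that $z<-R$ on $\Phi^t(\Lambda_0)$ for $t\le-A$, and $z>R$ on $\Phi^t(\Lambda_0)$ for $t\ge A$.
Put
\[P=\bigcup_{|t|\le A}\Phi^t(\Lambda_0),\]
and choose $D>R+\max_P|z|$.
The flow $\Phi^t$ lifts to the symplectization as the Hamiltonian flow of $\pm\rho$, where $\rho=y\,|\alpha(X)|$. The lifted flow preserves $\rho$.
Choose $\kappa>1$ with $\kappa^{-1}\le y/\rho\le\kappa$ over $P$.

Let $\chi\colon\R_{>0}\to[-A,A]$ be a smooth function with compact support and zero integral such that
\[\chi=-A\ \text{ on }[\kappa^{-3},1],\qquad\chi'>0\ \text{ on }(1,2),\qquad\chi=A\ \text{ on }[2,2\kappa^3].\]
Let $h$ be its compactly supported primitive.
For the right sign, the time-one map of $\pm h(\rho)$ moves each point along the lifted flow for time $\chi(\rho)$.
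The nonconstant trajectories starting on the cylinder over $\Lambda_0$ stay in a compact set over $P$.
Cutting off the Hamiltonian away from this set, we get a compactly supported Hamiltonian diffeomorphism $\Psi$ of $\hW\times\R^2$.
It takes the cylinder over $\Lambda_0$ to a Lagrangian whose slice at level $\rho$ is $\Phi^{\chi(\rho)}(\Lambda_0)$.

\smallskip
{\it Step 3: separating the ends.}
Choose $u$ equal to $1$ outside a compact set, with $|u'|\le1$, and with $u(y)=y$ on an interval containing $[\kappa^{-2},2\kappa^2]$ and all values of $y$ on the support of $\Psi$.
Choose a nondecreasing function $b$ with
\[b=-D\ \text{ for }y\le\kappa^{-2},\qquad b=0\ \text{ on }[\kappa^{-1},2\kappa],\qquad b=D\ \text{ for }y\ge2\kappa^2.\]
The map $\Theta(x,z,y)=(x,z+b(y),y)$ is symplectic. Put
\[N_0=\Theta\Psi\bigl(N_0(u,0)\bigr)=(\Theta\Psi\Theta^{-1})\bigl(N_0(u,b)\bigr),\qquad N_1=N_1(u,0).\]
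By Step 1, this pair is of the kind considered in (F3).

We determine $N_0\cap N_1$.
We have $|z|<R$ on $N_1$, and $|z|<D-R$ on $\Psi(N_0(u,0))$.
So there are no intersections with $y\le\kappa^{-2}$ or $y\ge2\kappa^2$.

If $\kappa^{-2}\le y\le\kappa^{-1}$, a point of $\Psi(N_0(u,0))$ has $\rho\in[\kappa^{-3},1]$, and so lies over $\Phi^{-A}(\Lambda_0)$.
It has $z<-R$, and $\Theta$ does not raise it. Hence there are no intersections in this range.
The range $2\kappa\le y\le2\kappa^2$ is excluded in the same way.

In the remaining range, $\Theta$ is the identity, $N_1$ is the cylinder over $\Lambda_1$, and $\rho\in[\kappa^{-2},2\kappa^2]$.
The intersection points are the pairs $(\rho,p)\in(1,2)\times\Lambda_0$ with $\Phi^{\chi(\rho)}(p)\in\Lambda_1$.
They correspond bijectively to the points counted in the statement, and they are transverse because $\chi'>0$.
Now (F3) gives the assertion.
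\end{proof}

\subsection{Comparison of open books}

For a monodromy $\psi$ of a page, fix a Riemannian metric on the completion and put
\[\ell(\psi)=\max\bigl\{\sup\|d\psi\|,\ \sup\|d\psi^{-1}\|\bigr\}.\]
This is finite and at least $1$, since $\psi$ has compact support.

\begin{theorem}\label{thm:comparison}
{\em
Let $\OB(W,\phi)$ and $\OB(W_*,\phi_*)$ be open books with bindings $K$ and $K_*$.
Suppose that there is a contactomorphism
\[H\colon\OB(W,\phi)\setminus K\to\OB(W_*,\phi_*)\setminus K_*\]
which preserves the fibration class up to sign.
Then, for all closed connected exact Lagrangians $L_0,L_1\subset\hW$, there is a constant $C$ such that
\[\hf(L_0,\phi^mL_1)\le C\,\ell(\phi_*)^{2m}\qquad\text{for all }m\ge0.\]
}
\end{theorem}

\begin{proof}
The map $H$ lifts to a contactomorphism $\widetilde H\colon\hW\times\R\to\hW_*\times\R$ with $\widetilde H\sigma=\sigma_*^{\epsilon}\widetilde H$, where $\epsilon=\pm1$.
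Let $\Phi^t$ be the flow which $\widetilde H$ carries to translation by $\epsilon t$ in the $\R$-direction.
Its generator is a contact vector field transverse to $\ker\alpha$.

We check the other assumption of Lemma \ref{lem:chords}.
A compact set is sent by $\widetilde H$ into $W_1\times\R$ for some compact set $W_1\supset W_*$.
We have $W_1\times\R=\bigcup_j\sigma_*^j(Q)$ for some compact set $Q$.
As $t\to\pm\infty$, the image of our compact set under $\Phi^t$ therefore lies in a union of sets $\sigma^{i}(\widetilde H^{-1}Q)$ with $i\to\mp\infty$.
On these sets, $z$ tends to $\pm\infty$, as required.

Let $\pi$ be the composition of $\widetilde H$ with the projection to $\hW_*$.
Its fibers are the orbits of $\Phi^t$, and $\pi\sigma=\phi_*^\epsilon\pi$.
The Legendrian $\sigma^m(\Lambda_1)$ lifts $\phi^mL_1$, and $\pi$ maps it to the immersed surface
\[\iota_m=\phi_*^{\epsilon m}\circ\pi|_{\Lambda_1}.\]
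The area of $\iota_m$ is at most $C_1\ell(\phi_*)^{2m}$, with $C_1$ independent of $m$.

It remains to bound an intersection number by this area. We average as in \cite{CGG24}.
Identify a neighborhood of $\Lambda_0$ with a neighborhood of the zero section of $J^1L_0$, by means of a Weinstein neighborhood of $L_0$.
Choose functions $g_1,\dots,g_N$ on $L_0$ whose $1$-jets span every fiber.
For $a$ in a small closed ball $\mathcal B\subset\R^N$, let $\Lambda_0^a$ be the $1$-jet of $\sum a_ig_i$.
It lifts an embedded Lagrangian which is Hamiltonian isotopic to $L_0$. The map
\[F\colon\mathcal B\times L_0\to\hW_*,\qquad F(a,x)=\pi(\Lambda_0^a(x))\]
is a submersion with compact domain.

It follows that
\[\mathcal Z_m=\{(a,x,p)\in\mathcal B\times L_0\times\Lambda_1\mid F(a,x)=\iota_m(p)\}\]
is an $N$-manifold immersed in $\mathcal B\times L_0$. Its volume is at most $C_2\operatorname{Area}(\iota_m)$, where $C_2$ depends only on $F$.
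The projection $\mathcal Z_m\to\mathcal B$ does not increase lengths.
By the area formula and Sard's theorem, it has a regular value $a$ with at most $C_2\operatorname{Area}(\iota_m)/\operatorname{Vol}(\mathcal B)$ preimages.

These preimages correspond to the trajectories of $\Phi^t$ from $\Lambda_0^a$ to $\sigma^m(\Lambda_1)$, and regularity of $a$ is the transversality assumption of Lemma \ref{lem:chords}.
By that lemma, their number is at least $\hf(L_0,\phi^mL_1)$.
\end{proof}

Taking $H$ to be the identity, we recover the fact that $\hf(L_0,\phi^mL_1)$ grows at most exponentially for every monodromy $\phi$.

\section{Growth under the twisted monodromies}\label{section:growth}

Throughout this section, we fix an admissible configuration and use the notation of Definition \ref{dfn:adm}.

\begin{proposition}\label{prop:growth}
{\em
There is an integer $k_0$ such that
\[\hf(V_k,\phi_k^mV_k)\ge k^{2m}\qquad\text{for all }k\ge k_0\text{ and }m\ge1.\]
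}
\end{proposition}

We write $V=V_k$ and $a_j=\hf(V,(\phi')^jV)$.
The next lemma says that $a_1$ is quadratic in $k$, and that no $a_j$ is of higher order in $k$.

\begin{lemma}\label{lem:aj}
{\em
There is a constant $C\ge1$, independent of $k$ and $j$, such that
\[a_1\ge2k^2\qquad\text{and}\qquad a_j\le9k^2C^j\qquad\text{for all }k\ge2\text{ and }j\ge1.\]
}
\end{lemma}

\begin{proof}
The map $\phi''$ is the identity on $V$. By (F1) and (F2),
\begin{align*}
a_1&=\hf\bigl(\tau_L^{2k-1}S,\ \tau_{M_1}\cdots\tau_{M_d}\tau_L^{2k}S\bigr)\\
&\ge\sum_i\hf(\tau_L^{2k-1}S,M_i)\,\hf(M_i,\tau_L^{2k}S)-\hf(S,\tau_LS)\\
&=2k(2k-1)d-1\ \ge\ 2k^2.
\end{align*}

Since $\tau_L$ preserves $L$, we have $\hf(L,\tau_L^iS)=1$ for all $i$.
Applying (F1) $2k$ times gives
\[\hf(L',V)\le\hf(L',S)+2k\,\hf(L',L)\]
for every closed exact Lagrangian $L'$.
We use this in both arguments of $a_j$, and obtain
\[a_j\le(2k+1)^2\max_{L_0,L_1\in\{S,L\}}\hf\bigl(L_0,(\phi')^jL_1\bigr).\]
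The maximum does not involve $k$, and it is at most $C^j$ by the remark after Theorem \ref{thm:comparison}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
For $j\ge1$ and $m\ge0$, put
\[u_{j,m}=\hf\bigl(V,(\phi')^j\phi_k^mV\bigr),\qquad x_m=u_{1,m},\qquad x_{-1}=1.\]
Then $u_{j,0}=a_j$. Since $\tau_V$ preserves $V$, we also have $x_m=\hf(V,\phi_k^{m+1}V)$.

For $m\ge1$, we have
\[(\phi')^j\phi_k^mV=\tau_{(\phi')^jV}\bigl((\phi')^{j+1}\phi_k^{m-1}V\bigr).\]
So (F1) gives
\begin{equation}\label{eq:rec}
|u_{j,m}-a_jx_{m-1}|\le u_{j+1,m-1}.
\end{equation}
Induction on $m$ yields $u_{j,m}\le\sum_{i=0}^ma_{j+i}\,x_{m-1-i}$.
Inserting this into \eqref{eq:rec} for $j=1$, we get
\begin{equation}\label{eq:lower}
x_m\ge a_1x_{m-1}-\sum_{i=2}^{m+1}a_i\,x_{m-i}\qquad(m\ge1).
\end{equation}

Assume that $k^2\ge18C^2$. We show by induction that $x_m\ge k^2x_{m-1}$ for all $m\ge0$.
For $m=0$, this follows from Lemma \ref{lem:aj}.
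For $m\ge1$, the induction hypothesis gives $x_{m-i}\le k^{-2(i-1)}x_{m-1}$ for $2\le i\le m+1$. Hence
\[\sum_{i=2}^{m+1}a_i\,x_{m-i}\le9C^2x_{m-1}\sum_{i\ge2}\Bigl(\frac{C}{k^2}\Bigr)^{i-2}\le18C^2x_{m-1}\le k^2x_{m-1}.\]
Since $a_1\ge2k^2$, the inequality \eqref{eq:lower} completes the induction.
Thus $x_{m-1}\ge k^{2m}$, which is the assertion.
\end{proof}

\section{Main results}\label{section:main}

Both main theorems rest on the following consequence of the last two sections.

\begin{proposition}\label{prop:distinct}
{\em
Fix an admissible configuration in $W$, and assume that $H^1(\OB(W,\phi_k);\Z)=0$ for all $k$.
Then there are integers $0=k(0)<k(1)<k(2)<\cdots$ such that the complements of the bindings in the manifolds $\OB(W,\phi_{k(i)})$ are pairwise non-contactomorphic.
}
\end{proposition}

\begin{proof}
The binding is connected. By the cohomology sequence of the pair and the Thom isomorphism, the first cohomology of its complement injects into $\Z$.
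So it is generated by the fibration class, and every diffeomorphism between two of the complements preserves this class up to sign.

Suppose that the complements for $k\ge k_0$ and for $l$ are contactomorphic.
By Proposition \ref{prop:growth} and Theorem \ref{thm:comparison}, there is a constant $C$ with
\[k^{2m}\le\hf(V_k,\phi_k^mV_k)\le C\,\ell(\phi_l)^{2m}\qquad\text{for all }m\ge1.\]
Therefore $k\le\ell(\phi_l)$.
It now suffices to choose each $k(i)$ larger than $k_0$, $k(i-1)$ and all the numbers $\ell(\phi_{k(j)})$ with $j<i$.
\end{proof}

\subsection{On Main Theorem \ref{main:sphere}}

\begin{proof}[Proof of Main Theorem \ref{main:sphere}]
The Dynkin diagram has at least three vertices, so Example \ref{eg:ADE} applies.
Consider the embeddings $f_k$ constructed in \S\ref{section:ob}. Recall that $f_0$ is the inclusion map.
They satisfy (a) by Proposition \ref{prop:formal}, and (b) by Proposition \ref{prop:standard}.
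By Proposition \ref{prop:distinct}, the subfamily $f_{k(i)}$ satisfies (c).
The last assertion follows because a contact isotopy of a closed submanifold extends to an ambient contact isotopy \cite{Gei08}.
\end{proof}

\subsection{On Main Theorem \ref{main:general}}

\begin{proof}[Proof of Main Theorem \ref{main:general}]
Write $Y=\OB(W_0,\psi)$ with $W_0$ Weinstein and binding $B$; such a presentation exists by (O4).
The manifold $B$ is connected because $W_0$ is a Weinstein $4$-manifold.

Take the manifolds $Y_k$, the contactomorphisms $H_k$ and the embeddings $f_k$ for $G=A_3$.
Form the connected sum $Y\#Y_k$ at a point of $B$ and at the center of $\Delta$, inside the ball on which the formal isotopies of Proposition \ref{prop:formal} are stationary.
Since the maps $H_k$ agree on $\Delta$, they extend by the identity to contactomorphisms
\[Y\#Y_k\to Y\#S^5\cong Y.\]
Their restrictions to $B\#K$ are contact embeddings.
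These embeddings are formally isotopic, because the formal isotopies of the $f_k$ extend by the constant one over the rest of $B\#K$.

By (O3), the submanifold $B\#K\subset Y\#Y_k$ is the binding of an open book with page $W_0\natural X(A_3)$ and monodromy $\tau_{V_k}\tau_L\tau_{M_1}\psi$.
The map $\psi$ is the identity near $S\cup L$, so this is the $k$-th monodromy of the admissible configuration with $d=1$ and $\phi''=\psi$.
Since $H^1(Y;\Z)=0$, Proposition \ref{prop:distinct} gives the required infinite subfamily.
\end{proof}

\subsection{Application}

We return to regular homotopy.
Tanabe \cite{Tan24} showed that the inclusion map of the link of a simple singularity is regularly homotopic to the immersion which Kinjo \cite{Kin15} associated with its Dynkin diagram, suitably oriented and composed with $\R^4\subset\R^5$.
All the embeddings $f_k$ are isotopic to the inclusion map, so we obtain the following.

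\begin{corollary}
{\em
Let $G$ be a Dynkin diagram of type $A$, $D$ or $E$ with at least three vertices.
Then the regular homotopy class in $S^5$ of the immersion associated with $G$ contains infinitely many contact isotopy classes of contact embeddings of the link, all in one smooth isotopy class.
}
\end{corollary}

For instance, this holds for the lens space $L(4,3)$, which is the link of $A_3$, and for the Poincar\'e homology sphere, which is the link of $E_8$.

\end{document}
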